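\documentclass[11pt,a4paper]{article}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[bookmarks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\def\ind{\mathrel{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}}

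\begin{document}

\begin{center}
  {\LARGE\bf Symmetric functions on strongly minimal sets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  We show that a non locally modular strongly minimal structure has, at
  almost every prime, as many symmetric functions as a field. This gives
  a form of Zilber's trichotomy that holds for all strongly minimal
  structures, strengthens Hrushovski's unimodularity theorem, and proves
  the restricted trichotomy for modules.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Artin's treatment of Galois theory \cite{artin} rests on the theorem
that a field is a finite extension of the invariants of any finite group
of automorphisms. Its simplest instance is that $n$ elements of a field
are algebraic over their symmetric functions. Poorer structures behave
differently: $n$ vectors have essentially one symmetric function, their
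sum, and $n$ elements of a pure set have none.

Pure sets, vector spaces and algebraically closed fields are the three
classical strongly minimal structures. Zilber conjectured that every
strongly minimal structure resembles one of them, and in particular that
one which is not locally modular interprets a field. Hrushovski
\cite{hr-new} constructed counterexamples that do not even interpret an
infinite group. The principal positive results obtained since then
assume a topology, or an ambient structure that supplies one. They
concern Zariski geometries \cite{hz} and structures interpreted in
algebraically closed fields, treated by Rabinovich \cite{rabinovich} for
the affine line, by Hasson and Sustretov \cite{hs} for curves, and by
Castle \cite{castle} and Castle, Hasson and Ye \cite{chy} in general. As
is pointed out in \cite{hs}, no statement about all strongly minimal
structures has taken the place of the conjecture.

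One may therefore ask which properties of fields follow from non local
modularity alone. We show that the existence of symmetric functions is
one of them, provided that the functions are allowed to be multivalued,
with a number of values prime to a given prime $\ell$.

Let $\Mm$ be strongly minimal, let $M_0$ be an $\aleph_0$-saturated
model, and let $O$ be a set of $\ell$ elements independent over
$M_0$. Call a tuple $u$ of elements of $M$ \emph{$\ell$-symmetric} if
its orbit under the automorphisms that fix $M_0$ pointwise and $O$
setwise is finite, of size prime to $\ell$. Let $\rho(\ell)$ be the
largest dimension over $M_0$ of an $\ell$-symmetric tuple.

\begin{mainthm}\label{trichotomy}
  Let $\Mm$ be any strongly minimal structure. For all but finitely many
  primes $\ell$,
  \[
    \rho(\ell)=
    \begin{cases}
      0    & \text{if $\Mm$ is trivial,}\\
      1    & \text{if $\Mm$ is locally modular and not trivial,}\\
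      \ell & \text{if $\Mm$ is not locally modular.}
    \end{cases}
  \]
\end{mainthm}

So, as far as this invariant can tell, there are only pure sets, vector
spaces and fields, and Hrushovski's examples count as fields. The first
two lines follow from the known structure theory. The third is a special
case of our main result (the terminology is recalled in
Section~\ref{background}).

\begin{mainthm}\label{main}
  Let $\Mm$ be strongly minimal and not locally modular. There is an
  integer $\kappa$ with the following property. For every prime
  $\ell>\kappa$, every model $M_0$ and every imaginary $e$, there is a
  real tuple $u$, interalgebraic with $e$ over $M_0$, whose number of
  conjugates over $M_0e$ is prime to $\ell$.
\end{mainthm}

It is classical that some real tuple is interalgebraic with $e$; the
point is the control of the number of conjugates. The earlier work on
symmetric functions that we know of goes in the opposite direction:
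Baldwin and Verbovskiy \cite{bv} show that Hrushovski's examples have no
$\emptyset$-definable symmetric functions depending on all of their
variables.

Theorem~\ref{main} has three consequences. The first is a version of
Artin's theorem for $\ell$-groups of automorphisms
(Corollary~\ref{artin}). The second concerns the closest earlier result,
Hrushovski's theorem \cite{hr-unimod} that a strongly minimal structure
is locally modular if it is \emph{unimodular}, that is, if any two
interalgebraic tuples of the same type have the same degree over each
other (see also \cite{kp,gw}). That theorem contains Zilber's theorem on
$\aleph_0$-categorical strongly minimal sets \cite{zilber}. We show that
it is enough for the two degrees to have the same $\ell$-adic valuation,
for a single large prime $\ell$ (Theorem~\ref{unimodular}). In
particular we obtain new proofs of both theorems.

The third consequence is the restricted trichotomy in ambient structures
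that need not have a topology or a finite dimension
(Theorem~\ref{relics}). For instance, every strongly minimal structure
interpretable in a module is locally modular. It was known that modules
interpret no infinite field \cite{epp}. However, reducts of one-based
theories of infinite rank need not be one-based, and include
Hrushovski's $\omega$-stable structure \cite{evans}.

The proof of Theorem~\ref{main} counts curves through a finite set of
points. Let an $\ell$-group act on a model, and suppose that it has too
few fixed points. We choose a family of curves and two orbits of the
same type, one lying on an invariant member of the family and the other
on an invariant curve unrelated to it. The same number of members of the
family pass through each orbit. Counting the invariant ones shows that
this number is prime to $\ell$ for the first orbit and divisible by
$\ell$ for the second. The families are prepared in
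Section~\ref{families}, and the count is made in
Section~\ref{construction}. The only deep input is Hrushovski's field
configuration theorem.

Finally, we mention the limits of these results. No field is
constructed, and by \cite{hr-new} none can be in this generality. We do
not know whether in Theorem~\ref{main} the number of conjugates of $e$
over $M_0u$ can also be made prime to $\ell$. Our application to free
groups covers only part of the definable sets.

\section{Model-theoretic background}\label{background}

In this section we fix notation and state the results that we quote. We
refer to \cite{marker,pillay} for details.

A structure $\Mm$ with infinite universe $M$ is \emph{strongly minimal}
if, in every elementary extension, each definable subset of the universe
is finite or cofinite. We take $\Mm$ large and saturated; a \emph{model}
is a small elementary substructure. An \emph{imaginary} is a class of a
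$\emptyset$-definable equivalence relation on some $M^n$. Finite tuples
from $M$ are called \emph{real}. A finite set $B$ of tuples is coded by
an imaginary $\code{B}$, fixed exactly by the automorphisms that
preserve $B$. Algebraic closure includes imaginaries unless we say
otherwise, and we often do not distinguish a model from its algebraic
closure.

We write $\dim(a/A)$ for Morley rank, which is finite and additive, and
$a\ind_A B$ for $\dim(a/AB)=\dim(a/A)$. For $a\in\acl(A)$ the
\emph{degree} $\deg(a/A)$ is the number of conjugates of $a$ over $A$,
so that
\[
  \deg(ab/A)=\deg(a/A)\deg(b/Aa).
\]
Every infinite algebraically closed subset of $M$ is a model, and a
model of infinite dimension is $\aleph_0$-saturated. A type over an
algebraically closed set is \emph{stationary}: it has a unique extension
of the same dimension to any larger set. We write $\Cb(a/A)$ for the
canonical base of $\tp(a/\acl(A))$. It is an imaginary in $\acl(A)$,
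fixed exactly by the automorphisms that fix this extension to all of
$\Mm$. For $A\subseteq B$ we have $a\ind_A B$ if and only if
$\Cb(a/B)\in\acl(A)$, and in that case $\Cb(a/B)=\Cb(a/A)$.

\begin{defn}
  Let $A$ be algebraically closed. A \emph{curve} over $A$ is a type
  $q=\tp(xy/A)$, where $x,y\in M\setminus A$ are interalgebraic over
  $A$. Its \emph{degree} is $\deg(y/Ax)$ and its \emph{freedom} is
  $\dim\Cb(xy/A)$.
\end{defn}

Thus the freedom is the dimension of the family in which the curve
moves. By stationarity, degree and freedom do not change when the curve
is extended to a larger algebraically closed set.

The structure $\Mm$ is \emph{trivial} if every element of $M$ algebraic
over a non-empty subset of $M$ is algebraic over one element of that
subset. It is \emph{locally modular} if and only if every curve has
freedom at most $1$ \cite[Proposition~II.2.6]{pillay}; the reader may
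take this as the definition. Neither property is affected by naming
parameters.

\begin{fact}[{\cite[\S 8.2]{marker}}]\label{wei}
  Over a model, every imaginary is interalgebraic with a real tuple, and
  hence with a real tuple whose coordinates are independent.
\end{fact}

We use Hrushovski's field configuration in the following form. It
combines the group configuration theorem \cite[Theorem~V.4.5]{pillay}
with the classification of groups acting on a strongly minimal set
\cite[Theorem~3.27]{poizat}; see also \cite[\S 4.1]{hs}.

\begin{fact}\label{fieldconf}
  Let $A$ be algebraically closed, and let $x,y,z\in M\setminus A$ be
  pairwise interalgebraic over $A$. Put $a=\Cb(xy/A)$, $b=\Cb(yz/A)$
  and $c=\Cb(xz/A)$. If $a\ind b$ and $\dim a=\dim b=\dim c\ge2$, then
  $\Mm$ interprets a strongly minimal field.
\end{fact}

The next fact, also due to Hrushovski, is needed only for the middle
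line of Theorem~\ref{trichotomy}.

\begin{fact}[{\cite[\S IV.5, \S V.1]{pillay}}]\label{locmod}
  Let $\Mm$ be locally modular and not trivial, and let $M_0$ be an
  $\aleph_0$-saturated model. There is a strongly minimal abelian group
  $G$, interpretable over $M_0$, such that $G/G(M_0)$ is a vector space
  over a division ring. Automorphisms over $M_0$ act on it linearly,
  and algebraic dependence over $M_0$ between elements of $G$ is linear
  dependence between their images.
\end{fact}

\section{Families of curves}\label{families}

\textbf{Throughout this section $\Mm$ is strongly minimal and not
  locally modular.}

We first name some parameters and define $\kappa$. There is a curve of
freedom at least $2$. Naming a realisation of a curve of positive
freedom lowers its freedom by one. So, after naming parameters, we may
fix $p\in M^2$ and $s=\Cb(p/s)$ such that $\tp(p/\acl(s))$ is a curve of
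freedom exactly $2$. We call it the \emph{basic curve}. We have
\[
  \dim p=\dim s=2,\qquad \dim(p/s)=\dim(s/p)=1 .
\]
If $\Mm$ interprets a strongly minimal field, we fix one, $F$, and name
its parameters. We then name a whole model. All of this is done
independently of $(p,s)$. Types over $\emptyset$ are now stationary. If
$F$ exists, Fact~\ref{wei} gives a generic $\xi_0\in F$ and an element
$x_0\in M$ interalgebraic with it.

Put $\hat p=\Cb(s/p)$. It records the pencil of curves through $p$;
identifying points with the same pencil is a device familiar from the
study of very ampleness \cite{hz,ch}. We claim that
$p\in\acl(\hat p)$. Otherwise, since $s\ind_{\hat p}p$, we would have
$\dim(p/\hat p)=\dim(p/\hat ps)=\dim(p/s)=1$. Then
$s=\Cb(p/\hat ps)\in\acl(\hat p)\subseteq\acl(p)$, which is false.

\begin{defn}\label{kappa}
  Let $\kappa$ be the largest of the following numbers: the degree of
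  the basic curve, $\deg(p/\hat p)$, and, if $F$ exists,
  $\deg(\xi_0/x_0)$ and $\deg(x_0/\xi_0)$.
\end{defn}

The same $\kappa$ serves if a larger model is named, since we may take
$p,s,\hat p,x_0,\xi_0$ independent from it.

\subsection{Curves of degree prime to \texorpdfstring{$\ell$}{l}}

The following lemma adapts Hrushovski's proof that pseudolinear strongly
minimal sets are locally modular (see \cite[\S V.3]{pillay}), keeping
track of degrees.

\begin{lemma}\label{large}
  For every prime $\ell>\kappa$ there are curves of arbitrarily large
  freedom whose degree is prime to $\ell$.
\end{lemma}

\begin{proof}
  Suppose first that $F$ exists. Let $a_0,\dots,a_m\in F$, $m\ge1$, be
  independent generics over $\xi_0$, let $A=\acl(a_0,\dots,a_m)$, and
  put $\eta=\sum a_i\xi_0^i$. Choose $y$ with $y\eta\equiv x_0\xi_0$.
  Then $\tp(x_0y/A)$ is a curve. Its degree divides
  $\deg(\xi_0/Ax_0)\deg(y/Ax_0\xi_0)$, and both factors are at most
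  $\kappa$. Its canonical base is interalgebraic with
  $\Cb(\xi_0\eta/A)$, which determines the polynomial. So its freedom is
  $m+1$.

  Suppose now that $\Mm$ interprets no strongly minimal field, and that
  the freedom of curves of degree prime to $\ell$ has a largest value
  $k$. The basic curve shows that $k\ge2$. Take such a curve of freedom
  $k$, with canonical base $a$, and a conjugate curve with canonical
  base $b\ind a$. Extend both to $A=\acl(ab)$, and let $(x,y)$ realise
  the first. The set of $z$ such that $(y,z)$ realises the second has
  size prime to $\ell$ and is invariant over $Axy$. We can therefore
  choose such a $z$ with $\deg(z/Axy)$ prime to $\ell$. The degree of
  the curve $\tp(xz/A)$ divides $\deg(y/Ax)\deg(z/Axy)$, so it is prime
  to $\ell$. Hence $c=\Cb(xz/A)$ has dimension at most $k$.

  On the other hand $y,z\in\acl(acx)$, so $\dim(yz/ac)=1$ and
  $b=\Cb(yz/A)\in\acl(ac)$. This gives $\dim c\ge\dim(b/a)=k$. Now
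  Fact~\ref{fieldconf} produces a strongly minimal field, a
  contradiction.
\end{proof}

\subsection{Cutting down a family}

We will need to cut a large family down to one in which finitely many
members pass through a given finite set. A curve may correspond to
several real parameters, and we must make sure that their number is
prime to $\ell$. Both aims are achieved by requiring pairs of
coordinates of the parameter to lie on generic basic curves.

\begin{lemma}\label{transversal}
  If $s\ind_p C$ and $p\notin\acl(C)$, then $s\ind C$.
\end{lemma}

\begin{proof}
  We have $\dim(s/C)=1+\dim(p/C)-\dim(p/Cs)$, so it suffices to show
  that $\dim(p/Cs)<\dim(p/C)$. If this fails, then
  $\dim(p/C)=\dim(p/Cs)=\dim(p/s)=1$. Hence $s=\Cb(p/Cs)\in\acl(C)$,
  contradicting $\dim(s/Cp)=1$.
\end{proof}

\begin{prop}\label{cut}
  Let $t\in M^d$ have dimension $d$, and let $\bar b$ be a tuple with
  $\dim(t/\bar b)=d-r$, where $1\le r\le d/2$. There is a finite tuple
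  of imaginaries $a$, with $a\ind_t\bar b$, such that:
  \begin{enumerate}[label=(\roman*)]
  \item $a\ind\bar b$ and $t\in\acl(a\bar b)$;
  \item $a$ is not independent from $t$;
  \item if a group $H$ of automorphisms fixes $a$ and preserves
    $\acl(t)$ setwise, then the size of the orbit $Ht$ has no prime
    factor greater than $\kappa$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Order the coordinates so that $t_1,\dots,t_{d-r}$ are independent
  generics over $\bar b$. Put
  \[
    p_i=(t_i,\,t_{d-r+i})\quad(1\le i\le r),\qquad
    w=(t_{r+1},\dots,t_{d-r}).
  \]
  Up to order, $t=(p_1,\dots,p_r,w)$. Each $p_i$ has the same type as
  $p$. Choose successively $s_i,\hat p_i$ with
  \[
    p_is_i\hat p_i\equiv ps\hat p
    \quad\text{and}\quad s_i\ind_{p_i}t\,\bar b\,s_1\dots s_{i-1}.
  \]
  Let $a=(w,s_1,\dots,s_r)$. Then $\dim(a/t\bar b)=\dim(a/t)=r$.

  We show by induction on $i$ that $t_i,\dots,t_r$ are independent
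  generics over $\bar bws_1\dots s_{i-1}$. For $i=1$ this is the choice
  of the ordering. If it holds for $i$, then $p_i$ is not algebraic over
  \[
    C_i=(\bar b,\,w,\,s_1,\dots,s_{i-1},\,t_{i+1},\dots,t_r).
  \]
  By Lemma~\ref{transversal} we get $s_i\ind C_i$, and the statement for
  $i+1$ follows.

  Since $s_i\ind C_i$ for every $i$, we have
  $\dim(a/\bar b)=(d-2r)+2r=d=\dim a$. Also
  $\dim(ta/\bar b)=(d-r)+r=d$. This proves (i). As $\dim(a/t)=r<d$, it
  also proves (ii).

  Let $H$ be as in (iii). It fixes $s_i$ and preserves $\acl(t)$, so it
  fixes the type $\tp(s_i/\acl(t))$. Since $s_i\ind_{p_i}t$, the
  canonical base of this type is $\hat p_i$. Thus $H$ fixes $\hat p_i$,
  and the orbit of $p_i$ under any subgroup of $H$ has at most
  $\deg(p/\hat p)\le\kappa$ elements. Now $H$ fixes $w$, so $|Ht|$ is
  the product over $i$ of the sizes of the orbit of $p_i$ under the
  stabiliser of $p_1,\dots,p_{i-1}$. Each factor is at most $\kappa$.
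\end{proof}

\section{Construction of symmetric functions}\label{construction}

We now prove Theorems~\ref{main} and \ref{trichotomy}. We begin by
checking that parameters may be added freely.

\subsection{A standard reduction}

\begin{lemma}\label{descent}
  Let $M_0\subseteq N$ be models and let $e$ be an imaginary with
  $e\ind_{M_0}N$. Suppose that $u\in\acl(Ne)$ is a real tuple such that
  $e\in\acl(Nu)$ and $\ell\nmid\deg(u/Ne)$. Then there is a real tuple
  with the same three properties over $M_0$.
\end{lemma}

\begin{proof}
  Let $m=\deg(u/Ne)$. Choose a tuple $c$ from $N$, a formula
  $\varphi(U,e,c)$ isolating $\tp(u/Ne)$, and a formula $\psi(E,U,Z)$
  true of $(e,u,c)$ which has finitely many solutions in $E$ for all
  values of $U$ and $Z$. The statement
  \begin{center}
    ``$\varphi(U,e,Z)$ has exactly $m$ solutions, and each of them
    satisfies $\psi(e,U,Z)$''
  \end{center}
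  belongs to $\tp(c/M_0e)$. This type does not fork over the model
  $M_0$, so it is finitely satisfiable in $M_0$. Hence the statement
  holds for some $c'$ from $M_0$. The $m$ solutions of $\varphi(U,e,c')$
  split into orbits over $M_0e$, and one of these has size prime to
  $\ell$. Any member of that orbit is as required.
\end{proof}

\subsection{Counting curves and proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
  Let $\kappa$ be as in Definition~\ref{kappa}, and fix $\ell>\kappa$,
  $M_0$ and $e$. After moving it by an automorphism, we may assume that
  the model named in Section~\ref{families} is independent from
  $M_0e$. Name the model generated by it and $M_0$. Let $N$ be a model
  of infinite dimension over the named one, with $N\ind e$. By
  Lemma~\ref{descent} it is enough to find $u$ over $N$.

  Let $N'$ be the model $\acl(Ne)$. The group $\Aut(N'/Ne)$ is
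  profinite. Let $P$ be a Sylow pro-$\ell$ subgroup of it, and let
  $D\supseteq N$ be the set of real elements of $N'$ fixed by $P$. The
  stabiliser of a tuple from $D$ contains $P$, so every such tuple has
  degree prime to $\ell$ over $Ne$. We therefore need to show that
  $e\in\acl(D)$. Assume not. By Fact~\ref{wei} there is an element
  \[
    x\in M\cap\acl(e),\qquad x\notin\acl(D).
  \]
  Let $\bar x=(x_1,\dots,x_n)$ enumerate the orbit $Px$. It lies in
  $\acl(e)$, so $\bar x\ind N$.

  \medskip\noindent\textbf{Step 1: two orbits of the same type.}
  By Lemma~\ref{large} there is a curve $q$ over $N$ of degree prime to
  $\ell$ and of freedom $d\ge2n$. Its canonical base is interalgebraic
  with a real tuple $t\in N^d$ of dimension $d$. The stabiliser of $x$
  in $P$ permutes the elements $y$ such that $(x,y)\models q$. Their
  number is prime to $\ell$, so one of them, say $y$, is fixed. The
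  orbit $B=P\cdot(x,y)$ then consists of $n$ realisations of $q$, one
  above each $x_j$. Write it as a tuple $\bar b=(\bar x,\bar y)$.

  Carry out this construction for infinitely many conjugates of $q$ over
  $N$ with independent canonical bases. These canonical bases all have
  the same type over $\bar x$, because $\bar x\ind N$. Given the
  canonical base and $\bar x$, there are only $(\deg q)^n$ candidates
  for $\bar y$. So the resulting tuples $\bar b$ realise finitely many
  types, and two of them have the same type. Denote the two sets of data
  by $q,t,B,\bar b$ and $q^*,t^*,B^*,\bar b^*$. Thus
  \[
    \bar b\equiv\bar b^*,\qquad t\ind t^*\bar x,\qquad
    \bar b\in\acl(t\bar x),\qquad \bar b^*\in\acl(t^*\bar x).
  \]

  \medskip\noindent\textbf{Step 2: the family.}
  Put $r=\dim(\bar y/\bar x)\le n$. Then $\dim(t/\bar b)=d-r$. Also
  $r\ge1$, since otherwise $xy\ind t$ and $q$ would have freedom
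  $0$. Let $a$ be given by Proposition~\ref{cut}. By stationarity we may
  replace $a$ with any tuple of the same type over $\acl(t)$ that is
  independent from $\bar b$ over $t$. Choose it in $N$, with
  $a\ind_t t^*$. Since $\bar x\ind N$, we have $a\ind_t t^*\bar x$. So
  the replacement is legitimate, and moreover
  \begin{equation}\label{indep}
    a\ind t^*\bar b^*.
  \end{equation}
  Both $\bar b$ and $\bar b^*$ are independent from $a$, and therefore
  $\bar b\equiv_a\bar b^*$. Define
  \[
    Z=\{t' : t'\code{B}\equiv_a t\code{B}\},\qquad
    Z^*=\{t' : t'\code{B^*}\equiv_a t\code{B}\}.
  \]
  These parametrise curves through $B$ and $B^*$ respectively. By
  Proposition~\ref{cut}(i) the set $Z$ is finite. An automorphism over
  $a$ sending $\bar b$ to $\bar b^*$ sends $Z$ to $Z^*$, so
  $|Z|=|Z^*|$. Both sets consist of tuples from $N'$, and both are
  $P$-invariant, as $P$ fixes $a$, $\code{B}$ and $\code{B^*}$. Orbits
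  of $P$ have $\ell$-power size, so the sets of fixed points satisfy
  \begin{equation}\label{congruence}
    |Z^P|\equiv|(Z^*)^P|\pmod\ell .
  \end{equation}

  \medskip\noindent\textbf{Claim.} If $t'\in Z^P$ then
  $\acl(t')=\acl(t)$. If $t'\in(Z^*)^P$ then $\acl(t')=\acl(t^*)$.

  \smallskip\noindent\emph{Proof.}
  Let $b$ be the point of $B$, respectively of $B^*$, with first
  coordinate $x$. Every point $b_0\in B$ has dimension $1$ over $t$, and
  $\Cb(b_0/t)$ is interalgebraic with $t$. By the definition of $Z$ and
  $Z^*$ we have $bt'\equiv b_0t$ for some such $b_0$. So $\dim(b/t')=1$,
  and $\Cb(b/t')$ is interalgebraic with $t'$.

  Both $t'$ and $N$ are contained in $D$, and $x\notin\acl(D)$. Hence
  $\dim(b/D)=\dim(b/t')=\dim(b/N)=1$, and
  \[
    \Cb(b/t')=\Cb(b/D)=\Cb(b/N).
  \]
  The last of these is the canonical base of $q$, respectively of $q^*$.
  \hfill$\square_{\text{Claim}}$

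  \medskip\noindent\textbf{Step 3: the count.}
  Every $t'\in Z^*$ has the type of $t$ over $a$, so it is not
  independent from $a$, by Proposition~\ref{cut}(ii). By \eqref{indep}
  it cannot be interalgebraic with $t^*$. The Claim now gives
  $(Z^*)^P=\emptyset$.

  Let $H$ be the group of automorphisms of $\Mm$ that fix $a$ and
  $\code{B}$ and preserve $\acl(t)$ setwise. The Claim gives
  $Z^P\subseteq Ht$. Conversely, the members of $Ht$ belong to $Z$ and
  are tuples from $N$, so they are fixed by $P$. Thus $Z^P=Ht$, and by
  Proposition~\ref{cut}(iii) its size is prime to $\ell$. This
  contradicts \eqref{congruence}.
\end{proof}

\begin{rem}
  Finitely many primes must be excluded. Let $\Mm$ be an $\ell$-to-one
  cover of an algebraically closed field, carrying only the relations
  pulled back from the field. For $O$ as in the introduction, every real
  element of $\acl(M_0O)\setminus M_0$ has degree divisible by $\ell$
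  over $M_0\code{O}$. So $\rho(\ell)=0$ for this prime.
\end{rem}

\subsection{The trichotomy}

\begin{proof}[Proof of Theorem~\ref{trichotomy}]
  If $\Mm$ is not locally modular, apply Theorem~\ref{main} to
  $\code{O}$. In the remaining cases write $O=\{x_1,\dots,x_\ell\}$. Let
  $P$ be a Sylow pro-$\ell$ subgroup of
  $\Aut(\acl(M_0O)/M_0\code{O})$, and let $D$ be its set of real fixed
  points. A tuple is $\ell$-symmetric exactly when it is fixed by a
  conjugate of $P$, so $\rho(\ell)=\dim(D/M_0)$. The group $P$ maps onto
  a Sylow subgroup of $\Sym(O)$, and hence is transitive on $O$.

  If $\Mm$ is trivial, each $u\in D$ is algebraic over $M_0x_i$ for some
  $i$. By transitivity this holds for every $i$, so $u\in M_0$.

  Otherwise let $G$ be as in Fact~\ref{locmod}. By Fact~\ref{wei} there
  is $g_1\in G$ interalgebraic with $x_1$ over $M_0$. Assume that $\ell$
  exceeds $\deg(g_1/M_0x_1)$ and $\deg(x_1/M_0g_1)$; these numbers can
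  be fixed in advance of $\ell$. Whenever $uh\equiv_{M_0}x_1g_1$ with
  $u,h\in\acl(M_0O)$, the elements $u$ and $h$ then have the same
  stabiliser in $P$. So $\dim(D/M_0)$ equals the dimension over $M_0$ of
  the $P$-fixed part of $G\cap\acl(M_0O)$.

  The orbit of $g_1$ is $\{g_1,\dots,g_\ell\}$, with $g_i$
  interalgebraic with $x_i$ over $M_0$. It gives a basis of the vector
  space $(G\cap\acl(M_0O))/G(M_0)$, which $P$ permutes transitively.
  Every fixed vector is therefore a multiple of the image of
  $g_1+\dots+g_\ell$. This sum is itself fixed by $P$ and is not in
  $G(M_0)$. Hence $\rho(\ell)=1$.
\end{proof}

\section{Applications}\label{applications}

\subsection{Fixed points and unimodularity}

\begin{cor}[Artin's theorem for strongly minimal structures]\label{artin}
  Let $\Mm$ be strongly minimal and not locally modular, and let
  $\ell>\kappa$ be prime. Let $M_0\subseteq M_1$ be models, and let $P$
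  be a finite $\ell$-group of automorphisms of $M_1$ fixing $M_0$
  pointwise. Then $M_1$ is algebraic over the set of its $P$-fixed
  elements.
\end{cor}

\begin{proof}
  For $x\in M_1$, apply Theorem~\ref{main} to $e=\code{Px}$. The
  conjugates of $u$ over $M_0e$ form a $P$-invariant set of tuples from
  $M_1$, of size prime to $\ell$. One of them, $u'$, is fixed by $P$,
  and $x\in\acl(e)\subseteq\acl(M_0u')$.
\end{proof}

Call $\Mm$ \emph{unimodular at $\ell$} if $\deg(a/b)$ and $\deg(b/a)$
have the same $\ell$-adic valuation whenever $a$ and $b$ are
interalgebraic real tuples of the same type.

\begin{thm}\label{unimodular}
  Let $\Mm$ be strongly minimal and not locally modular, let
  $\ell>\kappa$ be prime, and let $M_0$ be a model. For every $n$ there
  are $a,b\in M^n$, generic and interalgebraic over $M_0$, such that
  $\deg(b/M_0a)$ is prime to $\ell$, while $\deg(a/M_0b)$ is divisible
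  by the largest power of $\ell$ dividing $n!$.

  In particular $\Mm$ is not unimodular at $\ell$. So a strongly minimal
  structure that is unimodular at infinitely many primes is locally
  modular.
\end{thm}

\begin{proof}
  Let $a$ be generic over $M_0$, let $O$ be the set of its coordinates,
  and let $u$ be given by Theorem~\ref{main} for $\code{O}$. Take for
  $b$ a maximal subtuple of $u$ independent over $M_0$. It is an
  $n$-tuple interalgebraic with $a$. Put
  $\Gamma=\Aut(\acl(M_0O)/M_0\code{O})$. The stabiliser $\Gamma_b$
  contains $\Gamma_u$, so it has index prime to $\ell$.

  The stabiliser $\Gamma_a$ is the kernel of the surjection
  $\Gamma\to\Sym(O)$. Since it is normal, $\deg(b/M_0a)$ divides
  $[\Gamma:\Gamma_b]$, and so is prime to $\ell$. The image of
  $\Gamma_b$ in $\Sym(O)$ has index prime to $\ell$. Its order is
  $\deg(a/M_0b\code{O})$, which divides $\deg(a/M_0b)$. This proves the
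  first assertion.

  For the second, take $n=\ell$ and a finite tuple $c$ from $M_0$ over
  which both degrees are the same as over $M_0$. The tuples $ac$ and
  $bc$ have the same type, and their degrees over each other have
  different $\ell$-adic valuations.
\end{proof}

\begin{rem}
  Hrushovski's theorem \cite{hr-unimod} is the case in which $\Mm$ is
  unimodular at every prime. As he observed, this holds when $\Mm$ is
  $\aleph_0$-categorical, which gives Zilber's theorem. A new special
  case is that $\Mm$ is locally modular if the degrees of real tuples
  over real tuples involve only finitely many primes.
\end{rem}

\subsection{The restricted trichotomy}

Let $\Mm$ be a strongly minimal structure interpreted, with parameters,
in a structure $\Nn$, and let $X$ be its universe. In this subsection
algebraic closure is taken in the sense of the theory of $\Nn$.

\begin{lemma}\label{criterion}
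  Suppose that for infinitely many primes $\ell$ there are an
  algebraically closed set $A\supseteq\Nn$, in an elementary extension,
  and an elementary permutation $\sigma$ of $A$ of order $\ell$ fixing
  $\Nn$ pointwise, with the following property: some element of
  $X\cap A$ is not algebraic over $\Nn$ together with the
  $\sigma$-fixed elements of $X\cap A$. Then $\Mm$ is locally modular.
\end{lemma}

\begin{proof}
  The set $X\cap A$ is infinite and algebraically closed in the sense of
  $\Mm$. So it is a model of the theory of $\Mm$, extending $X(\Nn)$,
  and $\sigma$ acts on it by an automorphism. If $\Mm$ were not locally
  modular, Corollary~\ref{artin} would fail for large $\ell$.
\end{proof}

\begin{thm}\label{relics}
  In each of the following cases $\Mm$ is locally modular.
  \begin{enumerate}[label=(\roman*)]
  \item $\Nn$ is a module over any ring.
  \item The theory of $\Nn$ is stable and weakly eliminates imaginaries,
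    and any union of finitely many models that are independent over a
    common submodel is algebraically closed among real elements.
  \item $\Nn$ is a non-abelian free group of finite rank, $X$ is a
    definable subset of a Cartesian power of $\Nn$, and
    $X(\Nn*L)\ne X(\Nn)$ for some free group $L$ of finite rank.
  \end{enumerate}
\end{thm}

\begin{proof}
  (i) We use the following standard facts \cite[Chapter~2]{prest}.
  Definable sets in a module are Boolean combinations of cosets of
  pp-definable subgroups. The theory of a module is determined by the
  indices, finite or infinite, of these subgroups in one another. Pure
  embeddings between elementarily equivalent modules are elementary. A
  sufficiently saturated module is a direct summand of each of its
  elementary extensions.

  Call a quotient of a Cartesian power by a pp-definable subgroup a
  \emph{coset sort}. Coset sorts are closed under finite products and
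  commute with direct sums. Every imaginary $x$ is interalgebraic with
  an element $c$ of a coset sort. Indeed, let $v$ be a real
  representative of $x$. The global non-forking extension of
  $\tp(v/\acl(x))$ is determined by the pp-cosets it contains. These
  cosets are algebraic over $x$, and $x$ is definable over finitely many
  of them. By compactness there is an $m$ such that for $x\in X$ we can
  always arrange $\deg(c/x)\le m$.

  We may assume $\Nn$ sufficiently saturated. Take an elementary
  extension $\Nn\oplus L$ containing some $x_1\in X\setminus X(\Nn)$.
  Every index that is finite in $\Nn$ equals $1$ in $L$, so all the
  modules $\Nn\oplus L^j$ are elementarily equivalent. Fix a prime
  $\ell>m$, and let $\sigma$ act on $\Nn'=\Nn\oplus L^\ell$ by permuting
  the copies of $L$ cyclically. Its fixed submodule $\Nn_\sigma$ is a
  direct summand isomorphic to $\Nn\oplus L$. So it is an elementary
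  submodel, and $\Nn_\sigma^{\eq}$ is algebraically closed.

  If $x\in X(\Nn')$ is fixed by $\sigma$, so is the corresponding $c$,
  because $\ell>m$. For a coset sort $S$, the fixed part of
  $S(\Nn')=S(\Nn)\oplus S(L)^\ell$ is $S(\Nn_\sigma)$. Hence $c$, and
  with it $x$, lies in $\Nn_\sigma^{\eq}$. Now place $x_1$ in $\Nn'$
  using the first copy of $L$. The corresponding $c_1$ has a non-zero
  component in the first copy of $S(L)$ and zero components in the other
  copies. So $c_1\notin\Nn_\sigma^{\eq}$, and therefore
  $x_1\notin\Nn_\sigma^{\eq}$. Lemma~\ref{criterion} applies.

  (ii) By weak elimination of imaginaries and compactness, there is an
  $m$ such that each $x\in X$ is interalgebraic with a real tuple of
  degree at most $m$ over $x$. Let $\Nn_1\succ\Nn$ contain a new element
  of $X$. For a prime $\ell>m$, let $U$ be the union of $\ell$ copies of
  $\Nn_1$, independent over $\Nn$. By stationarity the cyclic
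  permutation $\sigma$ of the copies is elementary, and its only fixed
  points in $U$ are those of $\Nn$. The hypotheses give
  $\acl(U)=\dcl(U)$, so $\sigma$ extends to $\acl(U)$ with order
  $\ell$. If $x\in X\cap\acl(U)$ is fixed, so is the real tuple
  associated with it. That tuple then lies in $\Nn$, and $x\in X(\Nn)$.
  Lemma~\ref{criterion} applies.

  (iii) Let $\Nn'$ be the free product of $\Nn$ with $\ell$ copies of
  $L$, and let $\sigma$ permute the copies cyclically. Non-abelian free
  factors of a free group of finite rank are elementary subgroups
  \cite{km,sela}, so $\Nn\prec\Nn'$ and $X(\Nn')\ne X(\Nn)$. By
  uniqueness of normal forms the fixed subgroup of $\sigma$ is $\Nn$.
  Lemma~\ref{criterion} applies once more.
\end{proof}

\begin{rem}
  Hrushovski's $\omega$-stable \emph{ab initio} structure satisfies the
  hypotheses of (ii) (see \cite{vy}). So, although its generic type is
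  not locally modular, it interprets none of the strongly minimal
  structures of \cite{hr-new} obtained by collapsing it. The hypothesis
  of (iii), and the idea of permuting free factors, come from Sklinos's
  work on definable abelian groups; see \cite{bs}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{artin} E.~Artin. \emph{Galois Theory}. Notre Dame Mathematical
  Lectures 2, second edition, 1944.

\bibitem{bv} J.~T. Baldwin and V.~V. Verbovskiy. Towards a finer
  classification of strongly minimal sets. arXiv:2106.15567.

\bibitem{bs} A.~Byron and R.~Sklinos. Fields definable in the free
  group. arXiv:1512.07922.

\bibitem{castle} B.~Castle. Zilber's restricted trichotomy in
  characteristic zero. \emph{J. Amer. Math. Soc.} 37 (2024);
  arXiv:2209.00730.

\bibitem{ch} B.~Castle and A.~Hasson. Very ampleness in strongly minimal
  sets. arXiv:2212.03774.

\bibitem{chy} B.~Castle, A.~Hasson and J.~Ye. Zilber's trichotomy in
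  Hausdorff geometric structures. arXiv:2405.02209.

\bibitem{evans} D.~M. Evans. Trivial stable structures with non-trivial
  reducts. \emph{J. London Math. Soc.} (2) 72 (2005), 351--363.

\bibitem{epp} D.~M. Evans, A.~Pillay and B.~Poizat. A group in a group.
  \emph{Algebra and Logic} 29 (1990), 244--252.

\bibitem{gw} D.~Garc\'ia and F.~O. Wagner. Unimodularity unified.
  arXiv:1602.05173.

\bibitem{hs} A.~Hasson and D.~Sustretov. Incidence systems on Cartesian
  powers of algebraic curves. arXiv preprint, 2017.

\bibitem{hr-unimod} E.~Hrushovski. Unimodular minimal structures.
  \emph{J. London Math. Soc.} (2) 46 (1992), 385--396.

\bibitem{hr-new} E.~Hrushovski. A new strongly minimal set.
  \emph{Ann. Pure Appl. Logic} 62 (1993), 147--166.

\bibitem{hz} E.~Hrushovski and B.~Zilber. Zariski geometries.
  \emph{J. Amer. Math. Soc.} 9 (1996), 1--56.

\bibitem{kp} C.~Kestner and A.~Pillay. Remarks on unimodularity.
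  \emph{J. Symbolic Logic} 76 (2011), 1453--1458.

\bibitem{km} O.~Kharlampovich and A.~Myasnikov. Elementary theory of
  free non-abelian groups. \emph{J. Algebra} 302 (2006), 451--552.

\bibitem{marker} D.~Marker. \emph{Model Theory: An Introduction}.
  Springer, 2002.

\bibitem{pillay} A.~Pillay. \emph{Geometric Stability Theory}. Oxford
  University Press, 1996.

\bibitem{poizat} B.~Poizat. \emph{Stable Groups}. American Mathematical
  Society, 2001.

\bibitem{prest} M.~Prest. \emph{Model Theory and Modules}. Cambridge
  University Press, 1988.

\bibitem{rabinovich} E.~D. Rabinovich. \emph{Definability of a Field in
    Sufficiently Rich Incidence Systems}. QMW Maths Notes 14, 1993.

\bibitem{sela} Z.~Sela. Diophantine geometry over groups VI: the
  elementary theory of a free group. \emph{Geom. Funct. Anal.} 16
  (2006), 707--730.

\bibitem{vy} V.~Verbovskiy and I.~Yoneda. CM-triviality and relational
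  structures. \emph{Ann. Pure Appl. Logic} 122 (2003), 175--194.

\bibitem{zilber} B.~Zilber. \emph{Uncountably Categorical Theories}.
  American Mathematical Society, 1993.

\end{thebibliography}

\end{document}
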